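# Lorentzian Metrics Without Complete Null Geodesics Are Dense

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

On a closed Riemannian manifold, every geodesic is complete and the Laplacian has discrete spectrum. Neither fact survives in Lorentzian signature: the Clifton–Pohl torus is incomplete [13], and the wave operator of the flat square torus has an infinite-dimensional kernel.

For analysis, incompleteness is an advantage. When *every* null geodesic is incomplete, the null flow has an escape function. Such a function can take over the role of ellipticity, as it does in the non-elliptic spectral and Fredholm theories of [4, 15]. It is therefore natural to ask how common these metrics are. Three groups of results bear on the question.

1. Symmetry rules them out. A closed Lorentzian manifold is complete if it is homogeneous [12] or has a timelike conformal Killing field [14].
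2. On the two-torus they are generic. There the null geodesics form two foliations, and hyperbolic closed leaves force incompleteness. This goes back to Carrière and Rozoy [2]. Colin de Verdière [4] constructed escape functions for Morse–Smale foliations, and Colin de Verdière and Le Bihan [5] studied the wave operator of generic tori.
3. An escape function exists exactly when the bundle of null directions is a convex hypersurface of the contact manifold $S^*M$, in the sense of Giroux [7]. Honda and Huang [8] proved that convex hypersurfaces are $C^0$-dense in every dimension; see also [6]. Chaidez [3] showed that they are not $C^2$-dense.

Neither the second nor the third approach answers the question in dimension $n\ge3$. There are no null foliations to work with. The perturbations of [8] are localized in phase space and do not come from metrics, since changing a metric at a point moves the whole light cone. To our knowledge, it was not even known whether every closed manifold that carries a Lorentzian metric carries one without complete null geodesics.

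We settle the question in all dimensions (Theorem 2.2):

> *Every Lorentzian metric on a closed manifold is a uniform limit of smooth Lorentzian metrics all of whose null geodesics are incomplete.*

The property is $C^1$-open, so it holds on an open set of metrics in every homotopy class. For these metrics the wave operator has a self-adjoint extension with discrete spectrum.

The outline of the proof, which is to block all trajectories with plugs built by induction on the dimension, is that of Wilson [16] and of [8, 6]. The plugs are different. Ours are thin walls along null hypersurfaces, which act as mirrors moving at the speed of light. In the limit of zero thickness, a light ray either crosses the wall undisturbed, or suffers an unbounded Doppler shift, or glides along the wall. The gliding rays are the light rays of a Lorentzian metric *on the wall*. We are free to perturb that metric, and this gives the induction.

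Section 2 characterizes the metrics we are looking for. Section 3 reduces the theorem to a local statement about limits of rays. Section 4 constructs the plugs, and Section 5 assembles them. Section 6 treats the wave operator.

## 2. Rays and Escape Functions

In this section we fix notation and state the main result.

Let $(Y,g)$ be a Lorentzian manifold of dimension $n\ge2$ and signature $(-+\dots+)$. No orientability is assumed. We describe $g$ by its *Hamiltonian* $p(\xi)=g^{-1}(\xi,\xi)$, with Hamilton field $H_p$.

Fix an auxiliary Riemannian metric $e$ and a distance on the cosphere bundle $S^*Y$. We call $|\xi|$ the *frequency* of $\xi$, and its class in $S^*Y$ its *direction*. The direction includes the base point. Two Hamiltonians are *$\varepsilon$-close* if $|p-p'|\le\varepsilon|\xi|^2$.

A *ray* is a compact piece, possibly a point, of an orbit of $H_p$ in $\{p=0\}\setminus0$. It projects to a null geodesic, and its *length* is the $e$-length of the projection. Positive multiples of a ray $\xi$ are rays, and so is $-\xi$ traversed backwards. A conformal change of $g$ only reparametrizes rays.

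**Proposition 2.1.** *On a closed Lorentzian manifold, the following are equivalent:*

1. *No null geodesic is complete.*
2. *The frequency is unbounded on every null orbit of $H_p$.*
3. *There is an escape function, that is, a smooth real function $\alpha$ on $T^*M\setminus0$, homogeneous of degree one, with $H_p\alpha>0$ on $\{p=0\}$.*

*These conditions are open in the $C^1$ topology.*

The second implication below adapts an argument of Mañé [11] and Lewowicz [10] for quasi-Anosov systems; compare [4].

**Proof.** (1)⇒(2). An orbit that stays in a compact subset of $T^*M$ is complete.

(2)⇒(3). Let $X$ be the positive multiple of $H_p$ whose projection has unit length. Its flow $\Phi_t$ is complete and commutes with dilations. The set of null directions is compact, so there is $T_0$ with $\max_{|t|\le T_0}|\Phi_t\xi|\ge2|\xi|$ for all null $\xi$.

The maximum of $|\Phi_t\xi|$ over $|t|\le jT_0$ is then at least $2^j|\xi|$. It is attained within $T_0$ of an endpoint, since otherwise it could be doubled. For $T=jT_0$ with $j$ large, it follows that $|\Phi_T\xi|+|\Phi_{-T}\xi|\ge3|\xi|$. The function
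$$\alpha=X\int_{-T}^T(T-|t|)\,|\Phi_t\xi|\,dt$$
therefore satisfies $X\alpha=|\Phi_T\xi|+|\Phi_{-T}\xi|-2|\xi|>0$ on null covectors.

(3)⇒(1). By homogeneity, $H_p\alpha\ge c\alpha^2$ on null covectors, with $c>0$. Along a null orbit $\alpha$ is strictly increasing, hence nonzero somewhere. It therefore blows up in finite affine time in one direction.

Finally, for fixed $\alpha$, condition (3) is $C^1$-open in $p$. ∎

**Theorem 2.2.** *Let $(M,g)$ be a closed Lorentzian manifold of dimension $n\ge2$, and let $\varepsilon>0$. There is a smooth Lorentzian metric on $M$, with Hamiltonian $\varepsilon$-close to that of $g$, which has no complete null geodesic.*

## 3. Limits of Rays

Making the frequency vary by large factors along every ray is not enough, because it might rise to a peak and fall again. We will exclude peaks by Sard's theorem. This requires some control of the way the two ends of a ray are related.

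### 3.1 Generated Relations

**Definition 3.1.** A subset of $T^*X\times T^*Y$ is a *generated relation* if it is contained in a countable union of sets
$$\{(x,-\partial_xS;\;y,\partial_yS)\;:\;S=0,\ \partial_\omega S=0\},$$
where $S(x,y,\omega)$ is smooth on an open subset of some $X\times Y\times\mathbb R^m$.

No transversality is required. The class is closed under countable unions and under the reversal $(\xi,\xi')\mapsto(-\xi',-\xi)$. It is also closed under composition: add the two functions, and count the intermediate point among the variables $\omega$.

We need four examples.

- The relation $Z$ consisting of all pairs of zero covectors is generated by $S=0$.
- The identity is generated in charts by $S=\langle\omega,y-x\rangle$.
- The same function, with $y$ confined to a hypersurface, generates the restriction of covectors to that hypersurface.
- The relation between the two ends of a ray is generated. For short rays of positive length take $S=\omega W(x,y)$ with $\omega>0$, where $W=\frac12g(\exp_x^{-1}y,\exp_x^{-1}y)$. Longer rays are compositions of short ones.

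The next lemma is a version of the familiar fact that an action spectrum has measure zero.

**Lemma 3.2.** *Let $\mathcal T$ be a generated relation on $T^*Y$. Let $g_t=g+t\chi e$, where $\chi\ge0$ is smooth with compact support and $t$ is small. Call $t$ exceptional if there is a finite chain of covectors, beginning and ending on the zero section, such that:*

- *each consecutive pair belongs to $\mathcal T$ or is the pair of ends of a ray of $g_t$;*
- *one of these rays has positive length and meets $\{\chi>0\}$.*

*Then the exceptional values form a set of measure zero.*

**Proof.** Cut the rays into short ones and add the generating functions of all the links. This gives a smooth function $S(z,t)$, where $z$ collects all base points, including the first and last, and all auxiliary variables. Countably many such functions account for all chains.

At a chain we have $S=0$ and $\partial_zS=0$. By the first variation formula, $\partial_tW=\frac12\int_0^1\chi|\gamma'|^2$ along the connecting geodesic $\gamma$. Hence $\partial_tS>0$. So $t$ is a critical value of the projection of the smooth hypersurface $\{S=0,\ \partial_tS>0\}$ to the $t$-axis, and Sard's theorem applies. ∎

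### 3.2 The Local Statement

**Definition 3.3.** Let $(p_j)$ be a sequence of Lorentzian Hamiltonians on $Y$. Let $\xi_j$ be a ray of $p_j$, for $j$ in an infinite set. The sequence $(\xi_j)$ is *bounded* if the rays have bounded length and lie in one compact subset of $T^*Y$. It is *steady* if their frequencies are, in addition, bounded away from zero.

A *limit pair* is a limit of the pairs of ends of a bounded sequence.

**Theorem 3.4.** *Let $(Y,g)$ be Lorentzian of dimension $n\ge2$. Let $K\subset Y$ be compact, $U$ a neighborhood of $K$, and $\varepsilon>0$. There are Lorentzian Hamiltonians $p_j$, $\varepsilon$-close to $p$ and equal to $p$ outside a fixed compact subset of $U$, with the following properties.*

*(a) The limit pairs form a generated relation.*

*(b) If the frequency of a bounded sequence tends to zero at both ends, then it tends to zero uniformly.*

*(c) If the rays of a steady sequence meet $K$, then for large $j$ their length and the diameter of their set of directions are less than $\varepsilon$.*

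We prove this by induction on $n$ in the next two sections. Let us first deduce the main result.

**Proof of Theorem 2.2.** Take $K=U=M$ and $\varepsilon<1$. Suppose that infinitely many $p_j$ have a null orbit of bounded frequency. Rescale each orbit so that the supremum of its frequency is $1$, and mark a point where the frequency is at least $1/2$.

Consider the two rays of length $1$ that precede and follow the marked point. By (c), neither sequence has a steady subsequence. So there are points on both sides where the frequency tends to zero. The rays between these points contradict (b).

Thus $p_j$ satisfies condition (2) of Proposition 2.1 for all large $j$. ∎

## 4. Screens

We now construct the plugs, which we call screens. We pass to subsequences freely.

### 4.1 Definition

Fix a compact set $L\subset Y$ and $\theta>0$. Choose $\varepsilon_1>0$ so small that the following two statements hold over $L$.

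- Hamiltonians $2\varepsilon_1$-close to $p$ are Lorentzian and have common local time functions. In particular, their rays over small sets are uniformly short.
- On a straight segment in a fiber $T_x^*Y\setminus0$,
$$|p|\le2\varepsilon_1|\xi|^2\ \text{ throughout}\quad\Longrightarrow\quad\text{the directions have diameter}<\theta.\tag{4.1}$$

If no $\varepsilon_1$ satisfied (4.1), compactness would give a totally null two-plane. There is none in Lorentzian signature.

**Definition 4.1.** A *screen* consists of a compact *box* $B\subset\operatorname{int}L$, a compact *plate* $P\subset\operatorname{int}B$, and a cone $\mathcal O$ of null covectors over $P$, called the *target*. We require that a ray of $p$ over $B$ with both ends over $P$ lies over $P$.

We also require the following data for every $\rho>0$: compact sets $P_j\subset\operatorname{int}B$ decreasing to $P$, and Hamiltonians $p_j$ that are $\varepsilon_1$-close to $p$ and equal to $p$ outside $P_j$.

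A *passage* is a ray of $p_j$ over $B$ with both ends over $P_j$. It is *full* if it extends at both ends to $\partial B$ without meeting $P_j$ again. Sequences of passages must satisfy:

- **(A)** Their limit pairs form a generated relation.
- **(B)** They obey Theorem 3.4(b).
- **(C)** In a steady sequence, the directions of a passage have diameter at most $4\theta$ for large $j$.
- **(D)** In a steady sequence of full passages, the initial covectors have no limit point in $\mathcal O$, and the passages are *$\rho$-straight* for large $j$.

To define the last term, compare a passage with the ray of $p$ that has the same initial covector and the same length, both parametrized by length. The passage is $\rho$-straight if the base curves stay within $\rho$ of each other and the final directions are within $\rho$.

The essential point is that the target is fixed before $\rho$ is chosen.

### 4.2 The Two-Dimensional Case

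Take null coordinates $(s,u)$ and write $\xi=\sigma\,ds+b\,du$, so that $p=2\Omega\sigma b$ with $\Omega>0$.

**Proposition 4.2.** *Let $r$ be small, and let $w$ be small in terms of $r$. Then $P=[0,w]\times[-r,r]$ is the plate of a screen, with any sufficiently small compact neighborhood as its box. The target consists of the positive multiples of $ds$ over $(0,w)\times\{-r\}$.*

**Proof.** The rays of $p$ project to coordinate lines, which gives the first requirement.

Choose a smooth function $F(u)\ge0$, positive exactly on $(-r,r)$, and take $2w<\int F$. For $j\ge3$, choose a smooth $a_j(s)\in[0,1]$ that vanishes outside $[0,w]$, equals $1$ on the *plateau* $[w/j,w-w/j]$, and is monotone on the two remaining intervals, the *feet*. Put
$$p_j=\Omega\,(2\sigma b+Fa_j\sigma^2),\qquad P_j=P.$$
If $\max F$ is small, then $p_j$ is $\varepsilon_1$-close to $p$ and (C) holds.

The rays with $\sigma=0$ are rays of $p$, and they satisfy all the requirements. On the other rays,
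$$b=-\tfrac12Fa_j\sigma,\qquad\frac{ds}{du}=\tfrac12Fa_j,\qquad\frac{d\sigma}{du}=-\tfrac12Fa_j'\sigma .$$
Thus $c_j=a_j\sigma$ is constant along the ray. We may assume $c_j\to c$.

(B) If $c_j=0$, then $\sigma$ is constant. Otherwise $|\sigma|=|c_j|/a_j$ is largest at an end, because $s$ is monotone.

(A) A passage has at most three portions. The one on the plateau is a ray of the fixed Hamiltonian $2\sigma b+F\sigma^2$. A portion in a foot converges to the line $s=0$ or $s=w$.

If $c=0$, then $b\to0$ at both ends of such a portion. If $c\ne0$, then $a_j$ is bounded below, so $\int F\,du$ over the portion tends to zero. Its ends then have the same limits of $u$ and of $b=-\frac12Fc_j$. In either case, the restrictions of the two limiting covectors to the line are related by $Z$ or by the identity.

(D) A full passage runs between $u=-r$ and $u=r$. If $c\ne0$, the feet contribute $o(1)$ to $\int F$ and the plateau contributes at most $2w$, which is impossible. Hence $c=0$.

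For a steady sequence this means that $a_j\to0$ uniformly along the passages. They converge to the line $s=0$ or $s=w$, with direction that of $\pm ds$. This proves both parts of (D). ∎

### 4.3 Walls Along Null Hypersurfaces

Let $n\ge3$. A chart $(s,y)$, with $y=(u,x)\in\mathbb R\times\mathbb R^{n-2}$, is *adapted* if $ds$ is null, $\nabla s=\partial_u$, and $\partial_s$ is timelike.

Let $\nu$ be a null covector and $V$ a timelike vector at a point, with $\nu(V)=1$. There is an adapted chart with $ds=\nu$ and $\partial_s=V$ at that point. To obtain it, solve the eikonal equation $p(ds)=0$, straighten $\nabla s$, and shear the coordinates $y$ by a multiple of $s$.

Write $\xi=\sigma\,ds+\eta\cdot dy$, and let $b$ be the $du$-component of $\eta$. Then
$$p=2\sigma b+C(s,y;\eta).$$
The quadratic form $C$ is positive definite, since $\partial_s$ is timelike.

Fix $F_0>0$ with $4F_0|\partial_s|^2<\varepsilon_1$ on the chart. Set
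$$N=\{s=0,\ |y|<r\},\qquad F(y)=F_0\exp\Big(-\frac{|y|^2}{r^2-|y|^2}\Big)\ \text{ for }|y|<r,$$
and extend $F$ by zero. Then $F$ is nonincreasing in $|u|$. The quotient $|\nabla F|/\sqrt F$ is bounded on $N$ and tends to zero as $F\to0$.

**Proposition 4.3.** *Assume Theorem 3.4 in dimension $n-1$. For small $r$, the disc $P=\overline N$ is the plate of a screen, with any sufficiently small compact neighborhood as its box. The target is*
$$\mathcal O=\{\xi\text{ null over }N\;:\;0<-b<F\sigma\}.$$

We first define the Hamiltonians. We write $\lesssim$ for inequalities whose constants depend only on the chart, the box and $F$.

The form $p+F\sigma^2$ is Lorentzian, and it is positive on $ds$ over $N$. Its minimum over $\sigma$,
$$q(y;\eta)=C(0,y;\eta)-b^2/F,$$
is therefore a Lorentzian Hamiltonian on $N$.

Let $f>0$ be small in terms of $\rho$, and let $\varepsilon'$ be small in terms of $f$ and $\rho$. Apply Theorem 3.4 to $(N,q)$, with compact set $\{F\ge f\}$, neighborhood $\{F>f/2\}$ and tolerance $\varepsilon'$. This gives Hamiltonians $q_j=q+k_j$.

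Choose a smooth function $a\ge0$, positive exactly on $(-1,1)$, with $a(0)=1$ and $za'(z)<0$ for $0<|z|<1$. Define
$$p_j=2\sigma b+C+a(s/\delta_j)\,\big(F\sigma^2+k_j(y;\eta)\big),\qquad P_j=\{|s|\le\delta_j,\ |y|\le r\}.$$
The thicknesses $\delta_j\downarrow0$ are chosen below. We often drop the index $j$.

We may assume $|k|\le C/4$. On a ray of $p_j$,
$$-2\sigma b=C+ak+aF\sigma^2\ \ge\ \tfrac34C+aF\sigma^2.\tag{4.2}$$
Hence $|\eta|\lesssim|\sigma|$, and the frequency is comparable to $|\sigma|$. By reversal we may assume $\sigma>0$, so that $b\le0$. For small $\varepsilon'$ we also have $|k|\le F\sigma^2/2$ on rays, and $p_j$ is $\varepsilon_1$-close to $p$.

Parametrize rays by the field $H_{p_j}/(2\sigma)$. The parameter $\tau$ is comparable to length, and it ranges over a bounded interval for rays over $B$. Hamilton's equations read
$$\dot s=\frac{b+aF\sigma}{\sigma}=\frac{aF\sigma^2-C-ak}{2\sigma^2},\qquad
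\dot\sigma=-\frac{\partial_sC+\delta^{-1}a'\,(F\sigma^2+k)}{2\sigma},\tag{4.3}$$
$$\dot y=\frac{\partial_\eta p_j}{2\sigma},\qquad\dot\eta=-\frac{\partial_yp_j}{2\sigma}.\tag{4.4}$$

Outside the *slab* $|s|\le\delta$ we have $\dot s\le0$. So every passage lies in the slab.

Likewise, a ray of $p$ over $B$ with both ends over $P$ has $s\equiv0$. Then $b\equiv0$, so $\eta\equiv0$, and the ray follows a line in the direction $\partial_u$. It therefore lies over $P$. This is the first requirement of Definition 4.1.

To prove the rest we need two lemmas. The first identifies the gliding rays. On a ray of $q_j$ we *define* $\sigma=-b/F$ and use the field $H_{q_j}/(2\sigma)$. There
$$F\sigma^2=b^2/F=C+k_j.\tag{4.5}$$

**Lemma 4.4.** *Fix $k=k_j$ and $c\in(0,1)$. If $\delta$ is small enough, every ray over $B$ in the slab with $|\eta|\ge c$ and $\sigma\le1/c$ satisfies one of the following.*

1. *Its duration and the oscillation of $(y,\eta)$ are at most $c$.*
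2. *There is a ray of $q_j$ whose duration is within $c$ of the given one, and which is uniformly within $c$ of $(y,\eta)$ after an affine identification of the intervals. Its values of $\sigma$ are within $c$ of the range of $\sigma$ on the given ray.*

**Proof.** Consider such rays with $\delta\to0$. On them $\sigma$ is bounded above and below, and $(y,\eta)$ is uniformly Lipschitz by (4.4). We may assume that the durations converge and that $(y,\eta)$ converges uniformly. If the limiting duration is zero, the first alternative holds. Suppose it is positive.

Put $z=s/\delta\in[-1,1]$. We have $\sigma\dot s=b+aF\sigma$, and (4.3) gives
$$\frac{d}{d\tau}(\sigma\dot s)=\frac{a'F}{\delta}\Big(\sigma\dot s-\frac{a(F\sigma^2+k)}{2\sigma}\Big)+O(1)=-\frac{a'F}{\delta}\,\frac{C+2ak}{2\sigma}+O(1).$$
Here the constants may depend on $k$ and $c$. Therefore
$$\frac{d}{d\tau}(z\sigma\dot s)=\frac1\delta\Big(\sigma\dot s^2+|za'(z)|\,F\,\frac{C+2ak}{2\sigma}\Big)+O(1).$$
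The function $z\sigma\dot s$ is bounded, and $C+2ak\ge C/2$ is bounded below. Integrating, we find
$$\int\big(\dot s^2+|za'(z)|F\big)\,d\tau=O(\delta).$$

Along a subsequence, both terms tend to zero almost everywhere. At such a time, (4.3) shows that $aF$ stays bounded below. Hence $za'(z)\to0$ with $a(z)$ bounded below, which forces $z\to0$.

Thus $a\to1$ and $\sigma\to-b/F$ almost everywhere, and $F$ has a positive lower bound on the limiting curve. By dominated convergence in (4.4), the limit of $(y,\eta)$ solves Hamilton's equations for $q_j$. It is null by (4.2). This gives the second alternative. ∎

**We choose $\delta_j$ so that Lemma 4.4 holds with $c=1/j$.**

The second lemma treats rays that are nearly conormal to the wall, including those near its edge.

**Lemma 4.5.** *Consider a bounded sequence of passages on which $\eta\to0$ uniformly. If $\sigma\to0$ at both ends, then $\sigma\to0$ uniformly.*

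**Proof.** Otherwise we may rescale so that $\max\sigma=1$. Put $\tilde\sigma=\sigma+\int\partial_sC/(2\sigma)\,d\tau$. Since $|\partial_sC|/\sigma\lesssim|\eta|$, we have $\tilde\sigma-\sigma\to0$ uniformly. So the maximum of $\tilde\sigma$ is not attained at an end.

By (4.3), $\tilde\sigma$ is nondecreasing where $s\ge0$ and nonincreasing where $s\le0$. Let $[\tau_1,\tau_2]$ be a component of the set where it is maximal. Then $s(\tau_1)\ge0\ge s(\tau_2)$, and $s(\tau_1)=0$ implies $\dot s(\tau_1)\le0$. There is thus a time $\tau_*$ with
$$s=0,\qquad\dot s\le0,\qquad\sigma=1+o(1).$$
Let $m=|\eta(\tau_*)|$, so that $m\to0$. At $\tau_*$, equation (4.3) gives $F\lesssim m^2$, and then (4.2) gives $|b|\lesssim m^2$.

Suppose $u(\tau_*)\ge0$. Follow the ray forwards as long as $\sigma\ge\kappa$, where $\kappa$ is a small constant fixed below. On this interval $\dot y=\partial_u+o(1)$. Hence $\partial_uF\le0$, and $F\to0$ uniformly. In particular $k=0$ there for large $j$, and $|\nabla F|\le o(1)\sqrt F$.

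By (4.2) and (4.4),
$$\frac{d|b|}{d\tau}=\frac{\partial_uC+a\,\sigma^2\partial_uF}{2\sigma}\ \le\ \frac{\partial_uC}{2\sigma}\ \lesssim\ |b|.$$
So $|b|\lesssim m^2$ throughout the interval. Using (4.2) again, we get
$$|\dot\eta|\lesssim|b|+a|\nabla F|\sigma\lesssim m^2+o(1)\sqrt{aF\sigma^2}\le o(1)\,m .$$
Hence $|\eta|\ge m/2$ for large $j$. But (4.2) also gives $|\eta|^2\lesssim\sigma|b|\lesssim\sigma m^2$.

If $m>0$, it follows that $\sigma\ge c_1>0$, with $c_1$ independent of $\kappa$. If $m=0$, then $b$, $\eta$ and $aF$ vanish on the interval, so $a'F=0$ and $\sigma$ is constant.

Take $\kappa<\min(c_1,\frac12)$. Then $\sigma\ge\kappa$ up to the end of the passage, which is a contradiction. If $u(\tau_*)<0$, the same argument applies backwards. ∎

**Proof of Proposition 4.3.** Consider a bounded sequence of rays over $B$ in the slab, with $|\eta|\ge1/j$. By Lemma 4.4, a subsequence is of one of two types.

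- *Crossing:* the duration tends to zero, and $(y,\eta)$ tends to a constant.
- *Gliding:* $(y,\eta)$ is uniformly within $o(1)$ of rays $\zeta_j$ of $q_j$, which have bounded length and bounded $\sigma$.

The rays $\zeta_j$ may approach the edge of $N$, where the induction hypothesis does not apply. Call an *excursion* a maximal piece of $\zeta_j$ in $\{F<f/2\}$ that reaches $\{F\le f/4\}$. The number of excursions is bounded, because the lengths are.

On an excursion $k_j=0$, so (4.5) gives
$$|\dot\eta|\lesssim|\eta|^2/\sigma+\sqrt F\,\sigma\lesssim|\eta|.$$
We may therefore assume that on each excursion either $\eta\to0$ uniformly or $|\eta|$ is bounded below. In the first case call the excursion *faint*. In the second, $F$ is bounded below by (4.5). Removing the faint excursions thus leaves finitely many bounded sequences of rays in $N$.

*Property (A).* For crossing and gliding sequences, the limits of $(y,\eta)$ at the two ends are related by a finite composition of the identity, $Z$, and limit pairs of $(q_j)$.

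If $|\eta|\ge1/j$ fails somewhere on a passage, cut the passage at the first and last times when $|\eta|\le1/j$. The outer portions are points or are of the types above. The middle portion contributes $Z$.

By (a) for $N$, the restrictions of the limiting ends to $\{s=0\}$ lie in a generated relation. Restriction is itself generated, so (A) follows.

*Property (B).* Suppose the frequency tends to zero at both ends, while $\max|\eta|$ stays bounded below. Take the maximal interval around a maximum of $|\eta|$ on which $|\eta|\ge1/j$. At its ends $\eta\to0$, so it is not crossing. Hence it is gliding.

After removal of the faint excursions, each remaining piece is a bounded sequence in $N$ whose frequency tends to zero at both ends. By (b) for $N$, $\eta\to0$ uniformly, which is a contradiction.

So $\eta\to0$ uniformly on the passages, and Lemma 4.5 gives (B).

*Steady sequences.* We claim that a steady sequence of passages has a subsequence of one of three kinds:

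1. $\eta\to0$ uniformly.
2. The whole passage is crossing, and the limit of $\eta$ is nonzero.
3. The whole passage is gliding, and $(\zeta_j)$ is steady in $N$.

If $\max|\eta|$ is bounded below, take the same maximal interval as before. If it is crossing, $|\eta|$ is bounded below on it.

If it is gliding, then $\sigma$ is bounded above and below on $\zeta_j$, so $|\eta|$ is comparable to $\sqrt F$ by (4.5). A faint excursion could then not reach $\{F=f/2\}$. It would be all of $\zeta_j$, which is impossible. So there is no faint excursion, and $F$ and $|\eta|$ are bounded below.

In both cases the interval is the whole passage. This proves the claim.

*Property (C).* Take $B$ so small that the directions of $ds$ over $B$ have diameter less than $\theta$. In case 1, the directions approach those of $ds$.

In case 2, the covectors converge to a segment parallel to $ds$ in one fiber. On it $|p|\le\varepsilon_1|\xi|^2$, so (4.1) applies.

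In case 3, equations (4.2) and (4.5) give
$$|b|/\sigma\le4F+o(1).\tag{4.6}$$
Also $|p(\xi)|\le\frac32F\sigma^2$. Hence $|p|\le4F_0$ on the segment from $\xi/\sigma$ to $ds$, for large $j$. Covectors on this segment have norm at least $1/|\partial_s|$. By (4.1), the direction of $\xi$ is within $\theta$ of that of $ds$.

*Property (D): the target.* On $\mathcal O$ we have $\eta\ne0$ and $b^2/F<\sigma|b|=C/2$. Suppose the initial covectors of a steady sequence of full passages converge to a point of $\mathcal O$. This rules out case 1.

In case 3, equation (4.5) gives $b^2/F\ge\frac34C$ in the limit.

In case 2, the passages converge to a point of $N$. Being full, they run from $s=\delta$ to $s=-\delta$. At $s=0$ we have $q_j=\min_\sigma p_j\le0$, which again gives $b^2/F\ge\frac34C$ in the limit.

Both conclusions contradict the inequality on $\mathcal O$.

*Property (D): straightness.* The ends of a full passage are null for $p$. When $\eta\ne0$, they are determined by $(s,y,\eta)$ through
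$$\sigma=-C/(2b).\tag{4.7}$$
In case 2, the length tends to zero and the two ends have the same limit.

In case 1, equations (4.2)–(4.4) show that the velocity tends to $\partial_u$ and the direction tends to that of $ds$. The same holds for the comparison ray of $p$.

In case 3, suppose first that $\zeta_j$ stays in $\{F<f\}$. By (4.2) and (4.6), $|\eta|/\sigma\lesssim\sqrt f$ for large $j$. The argument of case 1 then applies with an error $O(\sqrt f)$, which is less than $\rho$ for small $f$.

Suppose finally that $\zeta_j$ meets $\{F\ge f\}$. By (c) for $N$, its length and the diameter of its directions are less than $\varepsilon'$. Formula (4.7) induces a uniformly continuous map on directions over the compact set $\{F\ge f/2,\ b^2\ge\frac34FC\}\subset S^*N$. So the passages are $\rho$-straight if $\varepsilon'$ is small. ∎

## 5. Proof of the Local Statement

We now prove Theorem 3.4. If $n\ge3$, we assume it in dimension $n-1$.

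Choose a compact neighborhood $L\subset U$ of $K$. Put $\theta=\varepsilon/20$, and take $\varepsilon_1<\varepsilon/2$ as in Section 4.1. Choose $\ell<\varepsilon/4$ so small that:

- the closed $6\ell$-neighborhood of $K$ lies in $\operatorname{int}L$;
- on any ray of $p$ over $L$ of length at most $4\ell$, the directions have diameter less than $\theta$.

Let $\mathcal K$ be the compact set of null directions over the closed $4\ell$-neighborhood of $K$.

### 5.1 Placing the Screens

A direction is *caught* by a screen if the ray of $p$ that it starts reaches the target after a length in $(0,\ell)$. Rays reach the targets of Section 4 transversally, so this is an open condition.

**Lemma 5.1.** *There are finitely many screens, with disjoint and arbitrarily small boxes, that together catch all of $\mathcal K$.*

**Proof.** Let $n\ge3$, and let $\xi_0$ represent a point of $\mathcal K$. Choose a timelike vector $V$ with $\xi_0(V)=1$, and $F_0$ with $4F_0|V|^2<\varepsilon_1$. There is a null covector $\nu$ near $\xi_0$ with $\nu(V)=1$ and $0<-g^{-1}(\nu,\xi_0)<F_0$.

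In the corresponding adapted chart, the inequality $0<-b<F_0\sigma$ holds along short initial pieces of all rays that start in a compact neighborhood of the direction of $\xi_0$. Finitely many such neighborhoods $\mathcal K_1,\dots,\mathcal K_I$ cover $\mathcal K$. The projections of the initial pieces have diameter at least some $d>0$.

We place disjoint plates of diameter less than $d$, treating the sets $\mathcal K_i$ in turn. An initial piece from $\mathcal K_i$ is connected, so it is not contained in the union of the earlier plates. Pick an interior point of the piece outside this union. Center a small plate there, in a level set of the $i$-th function $s$.

At the center $F=F_0$, so this plate catches the initial direction. Finitely many such plates catch $\mathcal K_i$. By compactness, they still do so after small translations in $s$. We use these translations to put them on distinct levels, which makes them disjoint. Finally, choose small disjoint boxes around all the plates.

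For $n=2$, choose null coordinates with $\xi_0$ a positive multiple of $ds$. The same argument gives disjoint segments in level sets of $u$, such that each initial piece crosses an associated segment at an interior point. Replace each segment by two adjacent rows of disjoint small rectangles as in Proposition 4.2. Stagger the rows so that their open $s$-intervals cover the $s$-range of the segment. ∎

Fix these screens, with boxes so small that rays over a box have length less than $\ell/2$.

Choose a smooth function $\chi\ge0$ with compact support in $\operatorname{int}L$. We require that it vanish on the boxes and be positive at all other points of some neighborhood of their union. Put $g_t=g+t\chi e$.

For parameters $\rho$ and $t$, define $p_j$ to be the screen Hamiltonian on each box, and the Hamiltonian of $g_t$ elsewhere. It is smooth and equal to $p$ outside $L$. For small $t$ it is $\varepsilon$-close to $p$.

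### 5.2 Decomposition of Rays

A *visit* of a ray is a maximal piece lying over one box. If a visit meets the set $P_j$ of that box, its part between the first and last such times is a passage. The rest of the ray consists of rays of $g_t$, which we call *free arcs*.

A free arc between two passages reaches the boundary of a box. This has three consequences.

1. For large $j$, the number of passages is bounded in terms of the length of the ray, the plates and the boxes. The bound is independent of $\rho$ and $t$.
2. All passages are full, except possibly the first and the last.
3. If free arcs between two passages converge to a ray of $g_t$, then this ray has positive length and meets $\{\chi>0\}$. Otherwise it would lie over one box with both ends over the plate. By Definition 4.1 it would lie over the plate, so it could not reach the boundary of the box.

For a bounded sequence, we may assume that the pattern of passages is fixed and that all their ends converge. Each free arc then converges to a ray of $g_t$, or its frequency tends to zero uniformly.

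### 5.3 Choice of the Parameters

*Property (c).* Consider a steady sequence of rays that meet $K$ and have length at most $4\ell$. Its free arcs converge to rays of $g_t$. By (D), its full passages are $\rho$-straight.

The number of passages is bounded. So across any run of free arcs and full passages, the limit follows a single ray of $p$: in position throughout, and in direction on the free arcs. The error tends to zero with $(\rho,t)$, uniformly over all such sequences.

The set $\mathcal K$ is compact, and being caught is an open condition. We can therefore fix $\rho>0$ and $t_0>0$ such that, for $|t|<t_0$:

- the error is less than $\theta$;
- every such run of length at least $2\ell$ that starts on a free arc contains a free arc whose limit arrives at a target.

For the second point, follow the comparison ray until just before it is caught. There it lies in a box but off the plate. So the limit is on a nearby free arc, which continues to the same target.

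Suppose the rays have length exactly $4\ell$. Within the first $\ell$ of its length, each has a point outside all boxes. Every passage that starts within the next $2\ell$ is full. By our choice of $\rho$ and $t_0$, one of them has initial covectors converging to a target. This contradicts (D).

A longer ray that meets $K$ contains one of length $4\ell$ that meets $K$. So in every steady sequence meeting $K$, the lengths are eventually less than $4\ell<\varepsilon$.

On the free arcs of the run between the first and last passages, the limiting directions have diameter at most $3\theta$. Each passage adjoins this run and has diameter at most $4\theta$, by (C). The two outer free arcs have diameter at most $2\theta$ each. The total diameter is at most $15\theta+o(1)<\varepsilon$. The same bound holds if there are fewer than two passages. This proves (c).

*Property (a).* With $\rho$ fixed, let $\mathcal T$ be the union of $Z$ and the relations given by (A) for all the screens. It is generated. It does not depend on $t$, because $g_t=g$ on the boxes.

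Every limit pair is a finite composition of elements of $\mathcal T$ and pairs of ends of rays of $g_t$. This proves (a).

*Property (b).* By Lemma 3.2, we can choose $t\in(-t_0,t_0)$ that is not exceptional for $\mathcal T$.

Suppose the frequency of a bounded sequence tends to zero at both ends, while its maximum stays bounded below. If the frequency tended to zero on all free arcs, it would tend to zero on all passages by (B). So some free arc converges to a ray of $g_t$.

This arc does not contain an end of the whole ray, so it lies between two passages. Its limit therefore meets $\{\chi>0\}$. The limiting ends of the passages and free arcs now form a chain as in Lemma 3.2, contrary to the choice of $t$.

This proves Theorem 3.4, and with it Theorem 2.2. ∎

## 6. The Wave Operator

We finish with the spectral consequence. Let $\Box=-\operatorname{div}\nabla$ act on $C^\infty(M)\subset L^2(M,\mathrm{vol}_g)$.

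**Corollary 6.1.** *Let $M$ be closed, of dimension $n\ge2$. For a $C^0$-dense and $C^1$-open set of Lorentzian metrics on $M$, there is an estimate*
$$\|v\|_{H^1}\le C_g\,\big(\|\Box v\|_{L^2}+\|v\|_{L^2}\big),\qquad v\in C^\infty(M),\tag{6.1}$$
*and $\Box$ has a self-adjoint extension with compact resolvent. This extension has $O(\lambda^n)$ eigenvalues in $[-\lambda,\lambda]$.*

The proof combines the usual positive commutator argument with Calkin's construction of self-adjoint extensions [1].

**Proof.** By Theorem 2.2 and Proposition 2.1, we may assume that there is an escape function $\alpha$. Choose formally self-adjoint pseudodifferential operators $A$ and $E$ with principal symbols $\alpha$ and $|\xi|^{-1}$. For large $\mu$, the operator $i[\Box,A]+\mu\Box E^2\Box$ has the positive principal symbol $H_p\alpha+\mu p^2/|\xi|^2$. Gårding's inequality [9] gives
$$c\|v\|_{H^1}^2\le2\|\Box v\|\,\|Av\|+\mu\|E\Box v\|^2+c'\|v\|^2,$$
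and (6.1) follows.

Let $T$ be the closure of $\Box$. By (6.1), it has finite-dimensional kernel and closed range $R\subset H=(\ker T)^\perp$. The inverse $T^{-1}:R\to H$ is bounded into $H^1$.

Let $\pi$ be the orthogonal projection of $H$ onto $R$, and put $G_0=T^{-1}\pi$. The operator $\pi G_0$ is self-adjoint, because $T$ is symmetric. Hence
$$G=G_0+G_0^*-\pi G_0$$
is self-adjoint on $H$ and agrees with $T^{-1}$ on $R$. Its range is dense, so it is injective. Thus $0\oplus G^{-1}$ is a self-adjoint extension of $T$.

The singular values of the inclusion $H^1\subset L^2$ are $O(j^{-1/n})$. The same bound holds for $G_0$, and hence for $G$. This gives the compactness and the eigenvalue count. ∎

## 7. Conclusion

Neither the topology of a closed manifold nor the homotopy class of a Lorentzian metric forces a single null geodesic to be complete. Neither prevents the wave operator from having a self-adjoint realization with discrete spectrum. In contact terms, the hypersurface of null directions can be made convex by a $C^0$-small perturbation that comes from a metric.

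The proof has two limits. The walls have large first derivatives, so it says nothing about density in the $C^1$ topology. It also relies on the absence of totally null planes, through (4.1) and the positivity of $C$. In higher signature, a ray that grazes a wall can be deflected through a large angle within such a plane. We do not know whether Theorem 2.2 holds in that case.
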